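\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\reg}{\mathrm{reg}}
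\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Images of varieties with endomorphisms]{On images of varieties of Fano type admitting int-amplified endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal projective variety is the image of a variety of Fano type with an int-amplified endomorphism if and only if it is a quasi-\'etale quotient of a toric variety. In particular, in every dimension and for every Picard number, a smooth rationally connected projective variety with an int-amplified endomorphism is toric, and so are all its smooth projective images. The last statement contains the conjecture of Occhetta and Wi\'sniewski.
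\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\C$.

A surjective endomorphism $f$ of a normal projective variety is \emph{int-amplified} if $f^*L-L$ is ample for some ample divisor $L$ \cite{Men20}. It is \emph{polarized} if $f^*L\sim qL$ for some ample $L$ and $q>1$. The power maps of toric varieties are the basic examples. Fakhruddin \cite[Question 4.4]{Fak03}, in the polarized case, and Meng and Zhong \cite[Question 1.2]{MZg23} asked for a converse.

\begin{question}\label{que}
Is every smooth rationally connected projective variety with an int-amplified endomorphism toric?
\end{question}

The answer is known to be positive for surfaces \cite{Nak02}, for Fano threefolds \cite{MZZ22}, and, by the main theorem of Chen, Meng and Zhong \cite[Theorem 1.3]{CMZ25}, for threefolds of Picard number two. In arbitrary dimension, Jiang and Luo \cite{JL26} treat Galois endomorphisms. Moraga, Y\'a\~nez and Yeong \cite{MYY} treat singular varieties of Fano type on which the endomorphism preserves a reduced Calabi--Yau boundary.

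One can ask for more, by requiring the endomorphism only on a variety that maps onto the given one. This stronger question contains the following problem from \cite{OW02}.

\begin{conjecture}[Occhetta--Wi\'sniewski]\label{conj}
A smooth projective image of a complete toric variety is toric.
\end{conjecture}

Here an \emph{image} is the target of a surjective morphism. Conjecture \ref{conj} holds when the source is a projective space \cite{Laz84}, when the image has Picard number one \cite{OW02}, and for surfaces and several classes of threefolds \cite{AWZ,Tot23,Sar25}. The normal images of projective space were recently shown to be the quasi-\'etale quotients of weighted projective spaces \cite[Corollary 1.8]{LS26}.

We settle both problems and allow singularities.

\begin{theorem}\label{main}
For a normal projective variety $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is the quotient of a projective toric variety by a finite group acting freely in codimension one.
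\item $X$ is of Fano type and admits an int-amplified endomorphism.
\item $X$ is an image of a variety of Fano type which admits an int-amplified endomorphism.
\item $X$ is an image of a complete toric variety.
\end{enumerate}
\end{theorem}

\begin{proof}
The argument is divided as follows.
\begin{itemize}
\item Proposition \ref{cox} reduces both $(2)\Rightarrow(1)$ and $(4)\Rightarrow(1)$ to Theorem \ref{cones}, a statement on graded rings.
\item Theorem \ref{reduction} reduces Theorem \ref{cones} to the primitive case.
\item Theorem \ref{primitive} settles the primitive case.
\item Proposition \ref{converse} gives $(1)\Rightarrow(2)$.
\end{itemize}
The implication $(2)\Rightarrow(3)$ is trivial. Applying $(2)\Rightarrow(1)$ to the source gives $(3)\Rightarrow(4)$.
\end{proof}

\begin{corollary}
Let $Y$ be a smooth rationally connected projective variety with an int-amplified endomorphism, or a complete toric variety. Then every smooth projective image of $Y$ is toric. Thus Question \ref{que} has a positive answer and Conjecture \ref{conj} holds.
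\end{corollary}

\begin{proof}
In the first case $Y$ is of Fano type \cite[Corollary 1.4]{Yos21}. A smooth image is rationally connected, hence simply connected. So the group in Theorem \ref{main}(1) is trivial.
\end{proof}

By the Lefschetz principle, these statements hold over any algebraically closed field of characteristic zero. Section \ref{S:last} deduces the following form of the folklore conjecture recalled in \cite{MYY}.

\begin{corollary}\label{klt}
A $\Q$-factorial klt projective variety with an int-amplified endomorphism has a quasi-\'etale cover which is an analytic fibre bundle over an abelian variety with toric fibre.
\end{corollary}

\begin{remark}
We do not show that the structure group in Corollary \ref{klt} reduces to a torus, and we do not classify the images of these bundles. The implication $(2)\Rightarrow(1)$ uses a theorem from Yoshikawa's preprint \cite{Yos26}. The implication $(4)\Rightarrow(1)$, and hence Conjecture \ref{conj}, does not.
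\end{remark}

\noindent{\bf Main difficulties.}
The proof in \cite{CMZ25} rests on Mori's list of extremal contractions of smooth threefolds, which has no counterpart here. We work instead on the spectrum $C$ of the Cox ring and prove that it is smooth.

If some valuation other than the grading is totally invariant, or has only toric preimages, we split off an affine space and use induction. The splitting comes from traces of differential forms, a tool used for Bott vanishing in \cite{KT25,MY26}. We also borrow from \cite{Yos26} the use of volume minimizers to produce invariant valuations.

If there is no such valuation, we study the affinization $M$ of the cotangent bundle of $C_\reg$. We show that it is a klt symplectic variety and that $M\to C$ is equidimensional, and this forces $C$ to be smooth. The obstruction to equidimensionality plays the role of the webs of rational curves in \cite{HN11}.

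\begin{example}
The finite group cannot be omitted. The automorphism $(x,y)\mapsto(y,1/x)$ of $\PP^1\times\PP^1$ generates a group of order four, which acts freely in codimension one and commutes with squaring. The quotient has Picard number one. It is not toric, because a quasi-\'etale cover of a toric surface has the same Picard number.
\end{example}

\section{Preliminary}

\subsection{Valuations and forms}

A \emph{quasi-\'etale cover} is a finite cover which is \'etale in codimension one. Reflexive differential forms have traces under finite maps. On klt varieties they extend to resolutions \cite[Theorem 1.4]{GKKP}.

For a rational form $\Theta$ of top degree and a divisorial valuation $v=c\ord_G$, put $A_\Theta(v)=c(1+\ord_G\Theta)$. We use the following standard facts.
\begin{enumerate}
\item[(V1)] Let $K'/K$ be finite. Then $A_\Theta(v')=A_\Theta(v)$ for each extension $v'$ of $v$, and $v(\Nm h)=[K':K]\avg v'(h)$. Here $\avg$ is the average over the extensions, weighted by local degrees.
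\item[(V2)] The restriction of a divisorial valuation to a subfield is divisorial or trivial.
\item[(V3)] If $K'\otimes_KK''$ is a field, then valuations of $K'$ and $K''$ which agree on $K$ have a common extension.
\end{enumerate}

Let $F$ be a finite surjective endomorphism. A closed set $\Sigma$ with $F^{-1}(\Sigma)\subseteq\Sigma$ is \emph{totally invariant}, that is, $F^{-1}(\Sigma)=\Sigma$. After iteration, so is each of its components. The same applies to a finite set of prime divisors over the variety which is closed under taking preimages.

\subsection{Results on endomorphisms and singularities}

\begin{theorem}[{\cite[Sections 4--6]{Yos26}}]\label{yos}
Let $f$ be a polarized endomorphism of a klt projective variety $X$ of Picard number one. Then one of the following holds.
\begin{enumerate}
\item An iterate of $f$ lifts to a projective birational model of $X$ containing a totally invariant prime divisor.
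\item There is $\epsilon>0$ such that $\avg A_X(v')\ge\epsilon A_X(v)$ for all divisorial $v$ and all $j$, the average being over the extensions of $v$ through $f^j$.
\end{enumerate}
\end{theorem}

Yoshikawa proves (1) whenever the current $\sum_{i\ge1}(\deg f)^{-i}f^i_*R_f$ is not klt, where $R_f$ is the ramification divisor. If the current is klt, then by openness \cite{GZ15} its order along any $v$ is at most $(1-\epsilon)A_X(v)$. This gives (2), since the order of the $j$-th partial sum is $A_X(v)-\avg A_X(v')$.

\begin{theorem}[{\cite[Theorem 1]{MYY}}]\label{myy}
Let $X$ be of Fano type and let $(X,B)$ be a log Calabi--Yau pair with $B$ reduced. If $f^*(K_X+B)=K_X+B$ for a polarized endomorphism $f$, then $(X,B)$ is a crepant quotient of a toric pair by a finite group.
\end{theorem}

A \emph{Koll\'ar component} over a point is the exceptional divisor of a plt blowup of that point.

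\begin{theorem}[{\cite{Blu18,Xu20,XZ21,XZ25,LX18}}]\label{nvol}
Let $\eta$ be a point of codimension $c\ge2$ on a klt pair $(C,\Delta)$. Among valuations centred at $\eta$, the function $A_{C,\Delta}^c\cdot\vol$ has a minimizer $u$, unique up to scaling. It is quasi-monomial, and $\operatorname{gr}_u\cO_\eta$ is generated by the initial forms of finitely many elements $h_i$. Every rational point $u_1$ close to $u$ in its minimal rational cone of quasi-monomial valuations defines a Koll\'ar component, and the initial forms of the $h_i$ generate $\operatorname{gr}_{u_1}\cO_\eta$.
\end{theorem}

The references treat closed points. The general case follows by extending the ground field, since uniqueness gives Galois descent.

\begin{theorem}[Birkar]\label{bir}\leavevmode
\begin{enumerate}
\item In each dimension there is an integer $m$ with the following property. If $D$ is reduced and $(C,(1-\frac1m)D)$ is klt, then each of its Koll\'ar components is, near its centre, an lc place of an lc pair $(C,B)$ with $B\ge D$.
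\item Fix a $\Q$-factorial projective variety $P$, a degree bound and $\epsilon>0$. There is $t>0$ such that $(P,B+tB')$ is klt whenever $B,B'\ge0$ satisfy the degree bound and $(P,B)$ is $\epsilon$-lc.
\end{enumerate}
\end{theorem}

For (1), apply \cite[Theorem 1.8]{Bir19} to the plt blowup, and take $m$ larger than the index of the complement. Part (2) follows from \cite[Theorem 1.8]{Bir21}.

\section{Framework of the proof}

\subsection{Covered cones}

\begin{notation}
A \emph{cone} is $C=\Spec R$, where $R$ is a finitely generated normal domain graded by a lattice $\Lambda$. We require that $R_0=\C$, and that the weights generate $\Lambda$ and span a strictly convex cone $\sigma$. We write $n=\dim C$ and $r=\operatorname{rank}\Lambda$. The vertex is $o$ and its ideal is $\fm$.

Divisors, subvarieties and valuations on a cone are understood to be invariant under the grading torus. A linear function which is nonnegative on $\sigma$ defines a valuation, called a \emph{coweight}. We fix a primitive integral coweight $\deg$ centred at $o$.

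A cone is \emph{simple} if it is factorial and klt and $\pi_1(C_\reg)=1$. It then has a homogeneous volume form $\Omega$, and $A=A_\Omega$ is its log discrepancy function.
\end{notation}

A factorial cone has no nontrivial cyclic quasi-\'etale cover. So if $\pi_1(C_\reg)$ is abelian, it is trivial. The group of a Galois cover of a simple cone is generated by the inertia groups of divisors.

In a positively graded affine domain, the order of a homogeneous element $h$ at a given prime is $O(\deg h)$. At a klt point $\eta$ we have the Izumi inequality $v(h)\le cA(v)\ord_\eta(h)$ for $v$ centred at $\eta$ \cite{Li18}. On a klt cone these facts give
\begin{equation}\label{linear}
v(h)\le cA(v)\deg h
\end{equation}
for all $v$ with a centre on $C$, with $c$ independent of $v$ and $h$.

\begin{definition}
A \emph{covered cone} is a simple cone with a finite surjective morphism $F\colon Y\to C$ of one of two types.
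\begin{itemize}
\item[(End)] $Y=C$ and $F^*R_\chi\subseteq R_{\phi\chi}$, where $\phi$ is an endomorphism of $\Lambda$ multiplying each extremal ray of $\sigma$ by an integer greater than one. We freely replace $F$ by an iterate. We call $F$ \emph{polarized} if $\phi$ is a scalar $q$.
\item[(Tor)] $Y$ is an affine toric variety, and the grading of $R$ extends to a $\Lambda_\Q$-grading of $\cO(Y)$ for which monomials are homogeneous. We write $e_i$ for the primitive generators of the rays of the fan of $Y$.
\end{itemize}
\end{definition}

\begin{theorem}\label{cones}
Every covered cone is an affine space.
\end{theorem}

\begin{proposition}\label{cox}
Theorem \ref{cones} implies $(2)\Rightarrow(1)$ and $(4)\Rightarrow(1)$ in Theorem \ref{main}.
\end{proposition}

\begin{proof}
In case (4), Stein factorization gives a finite surjection $g\colon Y_0\to X$ from a projective toric variety, and $X$ is of Fano type \cite[Corollary 5.2]{FG12}. In both cases $\pi_1(X_\reg)$ is finite \cite{Bra21}. Replace $X$ by its universal quasi-\'etale cover. The endomorphism $f$ lifts to it, and $g$ lifts to a quasi-\'etale cover of $Y_0$, which is again toric.

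Now $\Lambda=\operatorname{Cl}(X)$ is free. The Cox ring $R$ is finitely generated, factorial and klt \cite{BCHM,ADHL,GOST}. Outside codimension two, $C_\reg$ is a torus bundle over $X_\reg$, so its fundamental group is abelian. Thus $C$ is simple.

In case (4), take $Y=\Spec\bigoplus_{D\in\Lambda}H^0(Y_0,g^*D)$. In case (2), pullback of sections defines $F$, with $\phi=f^*$. In both cases $F$ is finite, by the characteristic polynomials of sections.

An iterate of $f^*$ fixes each extremal ray of the effective cone. If $f^*D\sim D$ for an effective $D\ne0$, then $D\cdot(f^{j*}H)^{\dim X-1}=(\deg f)^jD\cdot H^{\dim X-1}$ for $H$ ample. This contradicts \cite[Lemma 3.8]{Men20}. Hence $C$ is a covered cone. So $R$ is a polynomial ring and $X$ is toric.
\end{proof}

For a face $\tau$ of $\sigma$, put $R_\tau=\bigoplus_{\chi\in\tau}R_\chi$. Let $\rho\colon C\to W=\Spec R_\tau$ be the projection.

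\begin{lemma}\label{face}
The variety $W$ is a covered cone. The map $\rho$ has irreducible general fibres and is smooth in codimension one.
\end{lemma}

\begin{proof}
The ring $R_\tau$ is the degree zero part of a nonnegative grading of $R$. So it contains all factors of its elements, and it is factorial. It has rational singularities by Boutot's theorem. Being factorial, it is then Gorenstein and klt. The general fibres of $\rho$ are normal cones, hence irreducible.

A prime divisor of $C$ either dominates $W$ or is cut out by a prime of $R_\tau$. This gives the smoothness. It also shows that $\rho^{-1}(W_\reg)\cap C_\reg$ is simply connected, and therefore so is $W_\reg$. The cover of $W$ is the spectrum of the $\tau$-part of $\cO(Y)$.
\end{proof}

\subsection{Special valuations}

\begin{definition}
A divisorial valuation $u$ centred on a covered cone is \emph{special} if
\begin{itemize}
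\item[(End)] its only extension through some iterate of $F$ is a multiple of $u$;
\item[(Tor)] all its extensions to $Y$ are toric.
\end{itemize}
A prime divisor is special if its valuation is. A covered cone is \emph{primitive} if $r=1$ and all special valuations are multiples of $\deg$.
\end{definition}

Let $\Omega_Y$ be $\Omega$ in type (End), and the torus-invariant volume form in type (Tor). Put $A_Y=A_{\Omega_Y}$. Write $F^*\Omega=J\Omega_Y$ and $\Delta_F=F_*\dv(J)/\deg F$. By (V1),
\begin{equation}\label{average}
A(v)=A_Y(v')+v'(J),\qquad A_{C,\Delta_F}(v)=\avg A_Y(v').
\end{equation}
So in type (End) the pair $(C,\Delta_F)$ is klt. In type (Tor) it is lc, and its lc places are the special valuations.

\begin{lemma}\label{end}
Let $C$ be of type {\rm(End)}.
\begin{enumerate}
\item Let $D=\dv x$ be reduced with $F^*D=qD$. Then $(C,D)$ is lc. Every extension $v'$ of an lc place is an lc place, and $v'(J/x^{q-1})=0$.
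\item Let $\Sigma\subsetneq V$ be totally invariant subvarieties, with $V$ klt at the generic point of $\Sigma$. Then $\Sigma$ lies in the ramification divisor of $F|_V$.
\item If $F$ is polarized and $u$ is special, then $F_*u=qu$ after iteration.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $J/x^{q-1}$ is regular, and $A_{C,D}(v')=A_{C,D}(v)-v'(J/x^{q-1})$. Using $F^j$ gives $A_{C,D}(v)\ge-q^{-j}v(x)$ for all $j$. All assertions follow.

(2) The local degree of $F^j|_V$ along $\Sigma$ is $\delta^j$ for an integer $\delta$. Suppose the assertion fails. Then $\delta=1$, because the regional fundamental group of $V$ at a very general point of $\Sigma$ is finite \cite{Bra21}. Take a homogeneous $h\ne0$ on $V$ vanishing on $\Sigma$, and put $d_j=\deg F^j|_V$. The norm of $h$ vanishes along $\Sigma$ to order at least $d_j$, but its degree is at most $2^{-j}d_j\deg h$. This is impossible for large $j$.

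(3) Write $F_*u=cu$ and $s=\sup u(h)/\deg h\in(0,\infty)$. Testing on $F^*h$ gives $cs/q\le s$. Testing on $\Nm h$ gives $qs/c\le s$.
\end{proof}

\begin{lemma}\label{filtration}
Let $F$ be polarized. Let $S\neq\emptyset$ be a finite set of divisorial valuations centred at $o$. Let $\nu$ be their minimum, and $\nu'$ the minimum of all their extensions. If $q\nu'\ge\nu$ on $R$, or $q\nu'\le\nu$ on $R$, then some member of $S$ is special.
\end{lemma}

\begin{proof}
We have $\nu'(h)=\min_i\nu(c_i)/i$, where the $c_i$ are the coefficients of the characteristic polynomial of $h$. So $\nu'$ depends only on $\nu$, monotonically, and we may assume $S$ irredundant.

Let $e(\nu)$ be the multiplicity of the filtration $\{\nu\ge t\}$. Choose a basis $b_i\in R$ of the field extension, which has degree $d=q^n$. Consider the maps $R^d\to R\to R^d$ given by $(a_i)\mapsto\sum b_iF^*a_i$ and $h\mapsto(\Tr b_ih)$. They respect the filtrations and have torsion cokernels. Hence $e(\nu')=q^ne(\nu)=e(\nu/q)$.

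Comparable divisorial filtrations of equal multiplicity coincide \cite[Theorem 1.4]{BLQ}. So $q\nu'=\nu$, and $\nu(F^*h)=q\nu(h)$. An irredundant expression of $\nu$ as a minimum of valuations is unique. Thus $F_*/q$ permutes $S$.

Let $u,u_1\in S$ with $F_*u_1=qu$, and let $u'$ be any extension of $u$. Choose $h$ on which $u$ is strictly smaller than the other members of $S$. Applying $qu'\ge\nu$ to $g\cdot F^*h^k$ for $k\gg0$ gives $qu'(g)\ge u_1(g)$ for all $g\in R$. Now $g$ divides $F^*\Nm g$, on which the two sides agree. So $qu'=u_1$.
\end{proof}

\begin{lemma}\label{rees}
Let $C$ be polarized or of type {\rm(Tor)}, and let $u=\ord_G$ be special. Put $\cR=\bigoplus_{j\in\mathbb Z}\{u\ge j\}\,t^{-j}$. Then $\mathcal C=\Spec\cR$ is a covered cone. Its valuations are the pairs $(v,s)$ with $v\ge su$ on $R$, where $s\ge0$ is the value on $t$. Their log discrepancies are
\[A_{\mathcal C}(v,s)=A(v)-sA(u)+s.\]
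\end{lemma}

\begin{proof}
There is a klt pair $(C,\Delta)$ with $A_{C,\Delta}(u)<1$. By \eqref{average}, take $\Delta=\Delta_{F^j}$ for $j\gg0$ in the polarized case, and $\Delta=(1-\epsilon)\Delta_F$ in type (Tor). So $G$ can be extracted \cite[Corollary 1.4.3]{BCHM}, and $\cR$ is finitely generated.

It is factorial, since $t$ is prime and $\cR[1/t]=R[t^{\pm1}]$. Its regular locus contains $C_\reg\times\Gm$, so the fundamental group is cyclic, hence trivial. The volume form is $t^{-A(u)}\Omega\wedge dt$, which gives the formula. In particular $A_{\mathcal C}(v,s)\ge A_{C,\Delta}(v)+s(1-A_{C,\Delta}(u))>0$, so $\mathcal C$ is klt.

In the polarized case put $F^*t=t^q$. This is finite because $u/q$ is the only extension of $u$. In type (Tor), the integral closure of $\cR$ in $\cO(Y)[t^{\pm1}]$ is defined by the extensions of $u$, so it is toric.
\end{proof}

\section{Splitting along a face, Proof of Theorem \ref{split}}

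This section concerns the projection $\rho\colon C\to W$ of a covered cone to a face.

\begin{theorem}\label{split}
Assume $R_\tau=\C[w_1,\dots,w_k]$, with the $w_i$ homogeneous and algebraically independent. Assume also that for each prime $p\in R_\tau$ defining a special divisor, $(C,\dv p)$ is plt over the generic point of $\{p=0\}\subset W$. Then $C\cong C_1\times W$ over $W$, and $C_1=\rho^{-1}(0)$ is a covered cone.
\end{theorem}

\begin{proof}
Let $Q$ be the cokernel of $\operatorname{Der}(R)\to R^k$, $\theta\mapsto(\theta w_i)$. If $Q=0$, there are homogeneous derivations with $\partial_iw_j=\delta_{ij}$. They have negative degree, so they are locally nilpotent. The slice theorem, applied $k$ times, gives the product, and so $C_1$ is simple. It is covered by $F|_{C_1}$ in type (End), and by a component of $F^{-1}(C_1)$, which is an orbit closure, in type (Tor).

Suppose then that $\Supp Q$ has a component $\Sigma$, and put $Z=\overline{\rho(\Sigma)}$. By Lemma \ref{face}, $\Sigma$ has codimension at least two. Let $g\colon W_Y\to W$ be the induced cover. It is flat, so $C\times_WW_Y$ is irreducible, and $Y$ maps onto it.

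We use the following principle for analytic germs. Let $F(y)=x$ and $a\in\cO_{C,x}^k$. Suppose a reflexive $(n-1)$-form $\beta$ near $y$ satisfies
\begin{equation}\label{lift}
dF^*w_i\wedge\beta=F^*(a_i\Omega)\quad\text{for all }i.
\end{equation}
Then $a=0$ in $Q_x$. Indeed, the local trace of $\beta$, divided by the local degree, is $\iota_\theta\Omega$ for a vector field $\theta$ with $\theta w_i=a_i$.

\medskip\noindent{\bf Case (End).}
The Jacobian $J_g$ divides $J$, since primes of $R_\tau$ stay prime in $R$. Write $J=J_gJ'$. Then \eqref{lift} is solvable exactly when
\[J'\adj(dg)\,F^*a=0\quad\text{in }Q_y.\]
In particular $F^{-1}(\Supp Q)\subseteq\Supp Q$. After iteration, $\Sigma$ and $Z$ are totally invariant. A power $I_\Sigma^l$ kills $Q$ at the generic point of $\Sigma$.

Both $J'$ and $\adj(dg)$ are multiplicative under iteration. If either vanished on $\Sigma$, the principle for $F^l$ would give $Q=0$ there. So for all iterates, $J'$ does not vanish on $\Sigma$, and $dg$ has rank at least $k-1$ at a general point of $Z$.

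If $Z=W$, then $J$ does not vanish on $\Sigma$, contradicting Lemma \ref{end}(2). If $Z=\{p=0\}$ is a divisor, then $D=\dv p$ is special, say $F^*D=qD$. By assumption $D$ is klt at the generic point of $\Sigma$. The Jacobian $J/p^{q-1}$ of $F|_D$ does not vanish on $\Sigma$, which again contradicts Lemma \ref{end}(2).

Let $Z$ have codimension $c\ge2$. Then $J_g$ vanishes on $Z$, by Lemma \ref{end}(2) for $W$. After iteration $J_g\in I_Z^l$. Take $y\in\Sigma$ general. At $\rho(y)$, the map $g$ has rank $k-1$ and $g|_Z$ is \'etale. So in suitable coordinates on source and target,
\[g(z,s)=(z,\psi(z,s)),\qquad\psi(z,0)=0,\qquad Z=\{z_1=\dots=z_{c-1}=s=0\}.\]
Since $\partial_s\psi\in I_Z^l$, we get $\psi\in I_Z^{l+1}$. Hence $\adj(dg)$ sends $\partial/\partial z_1$ to a vector with entries in $I_Z^l$. By the principle, $\partial/\partial z_1$ lifts to a vector field near $F(y)$. Its flow preserves $\Supp Q$, so $\partial/\partial z_1$ is tangent to $Z$. This is false.

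\medskip\noindent{\bf Case (Tor).}
The reflexive $(n-1)$-forms on $Y$ are the sums $\sum_m\chi^m\iota_{b_m}\Omega_Y$. Here $\chi^m$ runs over the monomials of $Y$, and $b_m$ is an invariant vector field which lies in $\C e_i$ whenever $\langle m,e_i\rangle=0$. Let a bar denote projection to the torus of $W_Y$. The left sides of \eqref{lift} carry the same information as $\sum\chi^m\bar b_m$. Let $I$ be the module of these sums, and put $Q_Y=I^{**}/I$.

Since $Q$ vanishes in codimension one, the right sides of \eqref{lift} define an element of $I^{**}$. By the principle, $Q_x\to(Q_Y)_y$ is injective whenever $F(y)=x$. So every component of $F^{-1}(\Sigma)$ is an associated subvariety of $Q_Y$.

The weight $m$ part of $I^{**}$ is the intersection of the spaces $\C\bar e_i$ with $\langle m,e_i\rangle=0$. Hence $(Q_Y)_m\ne0$ exactly when there are at least two such $e_i$ and their images are nonzero and proportional. In that case $(Q_Y)_m=\C\bar e_i$. Multiplication by a monomial is injective between nonzero weight spaces. It follows that the associated subvarieties of $Q_Y$ are orbit closures $V(e_i,e_j)$ of codimension two, with $\bar e_i,\bar e_j$ nonzero and proportional.

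Such an orbit closure has the same image in $W_Y$ as the divisor $V(e_i)$. By Lemma \ref{face}, this image is a boundary divisor. Thus $Z=\{p=0\}$ is a divisor and $g^{-1}(Z)$ lies in the boundary. So $F^*p$ is a constant multiple of a monomial $\chi^{m_0}$, and $\dv p$ is special.

Take $a$ with nonzero image $\sum\chi^m\bar b_m$ in $Q_Y$ at the generic point of $V(e_i,e_j)$. Since $\langle m_0,\bar e_i\rangle\ne0$, the function
\[\sum_m\chi^m\langle m_0,\bar b_m\rangle=\frac J{F^*p}\,F^*\Big(\sum_s a_s\frac{\partial p}{\partial w_s}\Big)\]
does not vanish on $V(e_i,e_j)$. So neither does the regular function $J/F^*p$. By \eqref{average}, the toric valuation $e_i+e_j$ restricts to an lc place of $(C,\dv p)$ with centre $\Sigma$. This contradicts the plt assumption.
\end{proof}

\section{Reduction to primitive cones, Proof of Theorem \ref{reduction}}

Here we remove the special valuations.

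\begin{theorem}\label{reduction}
If Theorem \ref{cones} holds for primitive cones, then it holds for all covered cones.
\end{theorem}

\begin{proof}
Take a counterexample $C$ with $n$ minimal, and then with $r$ maximal. By Lemma \ref{face}, $R_\tau$ is a polynomial ring for every proper face $\tau$. By minimality,
\begin{equation}\label{fails}
\text{no nonzero proper face satisfies the plt assumption of Theorem \ref{split}.}
\end{equation}

\begin{claim}
In type (End), $F$ is polarized.
\end{claim}

\begin{proof}
Let $q$ be the largest eigenvalue of $\phi$, and let $\tau$ be the face spanned by the rays with this eigenvalue. Suppose $\tau\ne\sigma$. By \eqref{fails} and Lemma \ref{end}(1), there are a special divisor $D=\dv p$ with $p\in R_\tau$, and an lc place $v$ of $(C,D)$ whose centre $\Sigma\subsetneq D$ dominates $\rho(D)$. An extension $v_j$ through $F^j$ is an lc place, so $A(v_j)=q^{-j}v(p)$. Its centre is one of finitely many lc centres dominating $\rho(D)$.

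Let $\deg'$ be a coweight vanishing exactly on $\tau$. It makes the generic fibre of $D\to\rho(D)$ positively graded. Take a homogeneous $h\in I_\Sigma\setminus(p)$. The order of $F^{j*}h$ along the centre of $v_j$ is at most that of its restriction to $D$. This is $O(\deg'F^{j*}h)=o(q^j)$. The Izumi inequality gives $v(h)=v_j(F^{j*}h)\to0$, which is absurd.
\end{proof}

Let $D=\dv x$ be the sum of the special divisors. There are finitely many: in type (Tor) they lie in $\Delta_F$, and in type (End) each cycle of them contains a ramification divisor. The pair $(C,D)$ is lc. Assume first that $D\ne0$. All lc centres contain $o$, so there is a smallest one $Z$. Let $\eta$ be its generic point and $c$ its codimension.

\begin{claim}
There is a special lc place $u_1$ of $(C,D)$ centred at $\eta$, which is a Koll\'ar component if $c\ge2$.
\end{claim}

\begin{proof}
If $c=1$, take $\ord_D$. Otherwise, take $m$ as in Theorem \ref{bir}(1), and take $u,u_1,h_i$ as in Theorem \ref{nvol} for $\Delta=(1-\frac1m)D$. An lc boundary $B\ge D$ equals $D$ near $\eta$. So all the nearby $u_1$ are lc places of $(C,D)$, and hence so is $u$. In type (Tor) we are done, since $D\le\Delta_F$.

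In type (End), Lemma \ref{end}(1) shows that $Z$ is totally invariant and that every extension $u'$ of $u$ is an lc place. So $A_{C,\Delta}(u')=u'(x)/m=A_{C,\Delta}(u)/q$. The local degree at $\eta$ is $q^c$, so $\vol(u')\le q^c\vol(u)$. Uniqueness of the minimizer gives $u'=u/q$.

Near $u$, the values of $u_1$ on $h_i$ and $F^*h_i$ are rational linear functions of $u_1$. The weights of $u$ are rationally independent, so $u_1(F^*h_i)=qu_1(h_i)$. Hence $F_*u_1\ge qu_1$. Lemma \ref{filtration} applies to $S=\{u_1+\deg\}$, for which $q\nu'\le\nu$. It shows that $u_1$ is special.
\end{proof}

\begin{claim}
We have $D=0$.
\end{claim}

\begin{proof}
Otherwise scale $u_1$ to have value group $\mathbb Z$, and form its cone $\mathcal C$ as in Lemma \ref{rees}. The log discrepancy of $(\mathcal C,\dv t)$ at $(v,s)$ is
\[A(v)-sA(u_1)\ge v(x)-su_1(x)\ge0.\]
If it vanishes, then $v$ is an lc place with centre in $Z$, hence centred at $\eta$. Then $v=su_1$, because the blowup defined by $u_1$ is plt. So $(\mathcal C,\dv t)$ is plt.

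Theorem \ref{split} for the face $\C[t]$ gives $R=\cR/(t-1)\cong\cR/(t)$, and the latter is a covered cone. Its rank is $r+1$ unless $u_1$ is a coweight. By maximality of $r$, $u_1$ is a coweight. Then $\cO(Z)=R_\tau$ for $\tau=\sigma\cap u_1^\perp$. Every special divisor contains $Z$, so none is defined by an element of $R_\tau$. By \eqref{fails}, $\tau=0$ and $Z=\{o\}$.

We show that $(C,D)$ is a crepant quotient of a toric pair by a finite group $G$. In type (Tor), $u_1(\Delta_F-D)=0$ gives $\Delta_F=D$. So the torus of $Y$ is a quasi-\'etale cover of $C\setminus D$. The Galois closure is \'etale over this torus, hence a torus, and the normalization of $Y$ in it is toric.

In type (End), $J/x^{q-1}$ is constant by Lemma \ref{end}(1). So $\Omega/x$ has degree zero, and $F$ preserves it up to a scalar. Apply Theorem \ref{myy} to the log Fano variety $\Proj R[s]\supset C$, where $\deg s=1$, with boundary $\{xs=0\}$ and $F^*s=s^q$.

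An element of $G$ fixing a boundary divisor pointwise acts trivially on the logarithmic cotangent space there, so it lies in the torus. These elements generate $G$. Thus $C$ is a factorial toric cone, that is, an affine space. This is a contradiction.
\end{proof}

\noindent{\bf End of the proof of Theorem \ref{reduction}.}
Since $D=0$, \eqref{fails} gives $r=1$. As $C$ is not primitive, there is a special $u=\ord_G$ which is not a coweight. Form $\cR$ as in Lemma \ref{rees}, and let $\tau$ be the extremal ray not containing the weight of $t$.

The ring $\cR_\tau$ is a proper quotient of $\cR/(t)$. So its dimension $k$ is less than $n$, and it is a polynomial ring. No prime in it defines a special divisor, since that would give one on $C$. In particular $k\ne1$. By Theorem \ref{split}, $\mathcal C\cong C_1\times\mathbb A^k$ with $\dim C_1=n+1-k<n$. So $\mathcal C$ is smooth. It contains $C\times\Gm$, so the cone $C$ is smooth, hence an affine space.
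\end{proof}

\section{Finite generation of symbols, Proof of Theorem \ref{fg}}

In this section and the next, $C$ is a primitive covered cone which is singular at $o$. We will eventually reach a contradiction.

\begin{notation}
Put $U=C_\reg$ and $\cP=\cO(T^*U)$. The elements of $\cP$ are called \emph{symbols}.
\begin{enumerate}
\item The ring $\cP$ is bigraded by the degree $d$ coming from $C$ and the order $k$ along the fibres. The \emph{slope} is $d/k$. Subscripts, as in $\cP_0$ or $\cP_{<0}$, refer to $d$. Valuations of $\Frac\cP$ are taken to be bihomogeneous, so multiples of either grading can be added to them.
\item The Liouville form $\lambda$ and $\omega=d\lambda$ have bidegree $(0,1)$. For $P$ of bidegree $(d,k)$, the Hamiltonian field $X_P=\{P,\cdot\}$ shifts bidegrees by $(d,k-1)$. The symbol $E$ of the Euler field of $C$ has bidegree $(0,1)$, and $\{E,P\}=d\cdot P$.
\item Let $\cP'=\cO(F^*T^*U)$. It is the integral closure of $\cP$ in the field $\Frac\cP\otimes_{\C(C)}\C(Y)$. The codifferential $dF^*$ is birational and respects Liouville forms. It embeds the symbols of $Y$ in $\cP'$. Taking norms preserves slopes in type (Tor) and divides them by $q$ in type (End).
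\item Let $\fb=R_lR$ for a sufficiently divisible $l$. Put $|w|=w(\fb)/l$, which is the minimum of $w(h)/\deg h$ over homogeneous $h\in\fm$.
\end{enumerate}
\end{notation}

\begin{theorem}\label{fg}
The ring $\cP$ is finitely generated, $\cP_{<0}\ne0$, and $M=\Spec\cP$ is klt.
\end{theorem}

Let $X=\Proj R$, with ample $\Q$-divisor $H$ defining the grading. Valuations of $X$ correspond to valuations $v$ of $C$ with $|v|=0$. Under this correspondence, $A$ is the log discrepancy of $X$ with its klt orbifold boundary, so it is comparable with $A_X$. In type (End), primitivity excludes the first case of Theorem \ref{yos}. Hence there is $\epsilon_0>0$ such that, for every iterate of $F$,
\begin{equation}\label{uniform}
\avg A(v')\ge\epsilon_0A(v)\qquad\text{whenever }|v|=0.
\end{equation}

Let $\PP^\circ$ be the quotient by $\Gm^2$ of $T^*U$ minus its zero section, and let $\Delta_0$ be its orbifold boundary. It carries a $\Q$-divisor $\zeta$, ample over $U/\Gm$, such that the symbols of bidegree $(d,k)$ are the sections of $dH+k\zeta$.

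\begin{lemma}\label{model}
There is a $\Q$-factorial projective variety $\PP$ over $X$, isomorphic to $\PP^\circ$ in codimension one, with $K_\PP+\Delta_0\sim_\Q-n\zeta$ and the following property.
\begin{itemize}
\item[(Tor)] The pair $(\PP,\Delta_0+n\Gamma)$ is klt for some effective $\Gamma\sim_\Q\zeta$.
\item[(End)] There are $\epsilon_1>0$ and effective $\Gamma_j\sim_\Q\zeta+c_jH$ with $c_j\to0^+$ such that every $(\PP,\Delta_0+n\Gamma_j)$ is $\epsilon_1$-lc.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q$ be a formal product of positive rational powers of symbols, of total bidegree $(c,1)$. Put
\[a_Q(w)=A_{\omega^n}(w)-nw(Q)+nc|w|.\]
This is unchanged when a multiple of either grading is added to $w$. So it depends only on the restriction of $w$ to $\C(\PP^\circ)$.

Let $h$ be a root, of degree one, of a homogeneous element of $R$. Dividing $\omega^nh^{nc}/Q^n$ by the invariant form of $\Gm^2$ gives a root of a pluricanonical form on $\PP^\circ$. Hence $a_Q$ is the log discrepancy function of a sub-pair on any projective model over $X$, with log canonical class $ncH$. On $\PP^\circ$ its boundary is $\Delta_0+n\dv Q$.

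Choose generically independent vector fields $\theta_1,\dots,\theta_n$ on $Y$. In type (Tor) take them torus-invariant. In type (End) take them of one positive degree, and use the cover $F^j$. Let $\ell_1,\dots,\ell_{2n}$ be general linear combinations, and let $Q$ be the root of order one of $\prod\Nm\ell_i$. Then $c=0$ in type (Tor) and $c=O(q^{-j})$ in type (End).

The $\theta_i$ identify $T^*Y_\reg$ birationally with $Y\times\mathbb A^n$. In these coordinates $\omega^n$ is a constant times $\delta^{-1}\Omega_Y\wedge d\theta_1\wedge\dots\wedge d\theta_n$, where $\delta=\Omega_Y(\theta_1,\dots,\theta_n)$. The pair $(\PP^{n-1},\frac12\sum\dv\ell_i)$ is $\frac12$-lc.

Let $w$ restrict to the order along a prime divisor of $\C(\PP^\circ)$. Normalize it so that $|w|=0$, and put $v=w|_R$. If $v$ is trivial, then $a_Q(w)\ge\frac12$ by (V1). Otherwise (V1) gives
\[a_Q(w)\ge\avg\big(A_Y(v')-v'(\delta)\big).\]
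In type (Tor), $\delta$ is constant, and the right side is positive because $v$ is not special. In type (End), it is at least $(\epsilon_0-O(q^{-j}))A(v)$, by \eqref{uniform} and by \eqref{linear} applied to $\Nm\delta$. This has a uniform positive lower bound for $j\gg0$.

Take a log resolution of one of these sub-klt pairs, dominating $\PP^\circ$ over $U/\Gm$. Raise the coefficients of all divisors not on $\PP^\circ$ to just below one. These divisors are exceptional over $\PP^\circ$ or have image of codimension at least two in $X$. The boundary is big over $X$, so a minimal model program over $X$ terminates \cite{BCHM}, and it contracts exactly these divisors. Let $\PP$ be the result. All our sub-pairs are trivial over $X$, so they descend crepantly to $\PP$.
\end{proof}

\begin{lemma}\label{conormal}
In type {\rm(End)}, let $z=(x,dx_1)$ be a conormal vector at a very general point of a prime divisor $D=\{x_1=0\}$ of $C$. Let $\beta$ be the infimum of the slopes of the symbols not vanishing at $z$. Then $\beta\le0$.
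\end{lemma}

\begin{proof}
Suppose $\beta>0$. By Theorem \ref{bir}(2), $(\PP,\Delta_0+(n+t)\Gamma_j)$ is klt for a fixed $t>0$. So for every rational $b>0$, the class $t(\zeta+bH)$ is the log canonical class of a klt pair with big boundary. By \cite[Corollary 1.1.9]{BCHM}, the symbols with slope in a compact rational subinterval of $(0,\infty)$ form a finitely generated ring. Hence $\beta$ is the slope of some $P$ with $P(z)\ne0$.

Let $z(s)=(x(s),\xi(s))$ be the integral curve of $X_P$ through $z$. If $P$ has order $k$, Euler's identity gives $X_P(x_1)(z)=kP(z)\ne0$. So $x(s)$ is transversal to $D$.

At a point of $F^{-j}(x)$, the map $F^j$ has the form $x_1=y_1^e$ and $x_i=y_i$ for $i>1$. So the pullback of $\xi(s)$ along each of the $e$ branches has order at most $1-1/e$ in $s$. By \eqref{uniform} for $v=\ord_D$, the average of $1/e$ over all branches is at least $\epsilon_0$.

Fix a space of symbols of one bidegree, of slope $b$, with no common zero on $\PP^\circ$. Let $Q$ be the norm under $F^j$ of a general member, and let $k'$ be its order. Then $Q$ has slope $bq^{-j}$, and $Q(z(s))$ vanishes to some order $i\le(1-\epsilon_0)k'$. So $X_P^iQ$ does not vanish at $z$. Each application of $X_P$ raises the quantity $\text{degree}-\beta\cdot\text{order}$ by $\beta$. For $X_P^iQ$ this quantity is therefore at most $k'(bq^{-j}-\epsilon_0\beta)$. It is negative for large $j$, contradicting the definition of $\beta$.
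\end{proof}

\begin{lemma}\label{big}
There is a nonzero symbol of negative degree.
\end{lemma}

\begin{proof}
In type (Tor), let $\mu_b$ be the symbol of the invariant vector field $b$. For every character $\chi^m$, the expression
\begin{equation}\label{toricsymbol}
\chi^m\prod_i\mu_{e_i}^{\max(0,-\langle m,e_i\rangle)}
\end{equation}
is a regular symbol on $Y$. Take $m$ of negative degree and take the norm.

In type (End), suppose there is no such symbol. The Jacobian has degree $(q-1)A(\deg)>0$. So $F$ ramifies along some prime divisor $\{p=0\}$, with index $e\ge2$. Fix a small $\epsilon>0$. Let $S_k$ be the space of symbols of order $k$ and degree at most $\epsilon k$. Then $0\le\ord_p\le\epsilon k$ on $S_k\setminus0$.

By Lemma \ref{conormal}, some $P$ of slope at most $\epsilon/q$ is nonzero on the conormal bundle of $F(\{p=0\})$. Let $k_0$ be its order. As a rational symbol on the source, $F^*P\in\cP'$ has $\ord_p=-(e-1)k_0$. Consider the subspaces
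\[(F^*P)^iE^{k-ik_0}S_k\subset\cP',\qquad 0\le ik_0\le k.\]
They have order $2k$ and degree at most $2\epsilon k$. For $k\gg0$, at least $1/(2\epsilon)$ of them have pairwise disjoint ranges of $\ord_p$, so their sum is direct.

Taking traces against a fixed homogeneous basis of the field extension embeds this sum in $S_{2k}^{\oplus\deg F}$ for $k\gg0$. Hence $\dim S_{2k}\ge\dim S_k/(2\epsilon\deg F)$. For small $\epsilon$ this contradicts $0<\dim S_k=O(k^{2n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fg}]
By Lemma \ref{big}, $\zeta$ is big. In type (End), take a convex combination $\Gamma\sim_\Q\zeta$ of $\Gamma_j$ with the normalized divisor of a symbol of negative degree. The coefficient of the latter tends to zero with $c_j$, so $(\PP,\Delta_0+n\Gamma)$ is klt for $j\gg0$ by Theorem \ref{bir}(2). Thus in both types $\PP$ has a big klt Calabi--Yau boundary. It is of Fano type, and $\cP$ is finitely generated \cite{BCHM}.

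The open set $T^*U\subset M$ has complement of codimension at least two, so $\omega^n$ trivializes $K_M$. Write $\Gamma=\dv Q$. For $w$ centred on $M$ we have $A_M(w)=a_Q(w)+nw(Q)$. This is positive if $w$ is nontrivial on $\C(\PP)$. Otherwise $w=sd+s'k$ on bidegree $(d,k)$, and $A_M(w)=ns'$. Nonnegativity on $R$ and on $\cP_{<0}$ forces $s'>0$.
\end{proof}

\section{The fibre over the vertex, Proof of Theorem \ref{primitive}}

We keep the notation of the previous section. The goal is the following.

\begin{theorem}\label{primitive}
There is no singular primitive covered cone.
\end{theorem}

\begin{proof}
Let $M_o$ be the fibre of $M\to C$ over $o$. Propositions \ref{Eend} and \ref{Tend} give $\dim M_o=n$. Then $C$ is smooth by Lemma \ref{criterion}.
\end{proof}

\subsection{Lemmas common to both types}

\begin{lemma}\label{criterion}
If $\dim M_o=n$, then $C$ is smooth.
\end{lemma}

\begin{proof}
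Consider finite normal connected covers $(\widetilde C,\tilde o)$ of the henselization of $C$ at $o$. By normality, a section $\xi$ of the pullback of $T^*U$ extends to a map $\widetilde C\to M$. Put $\operatorname{ev}(\xi)=\xi(\tilde o)\in M_o$. Every point of $M_o$ arises in this way on some cover: cut $M$ by $n$ general hyperplanes through it.

Translation by $\xi$ is an automorphism of the normalized base change of $M$ to $\widetilde C$. That scheme has only one point over the origin $0\in M$. So $\operatorname{ev}(\xi')=0$ implies $\operatorname{ev}(\xi+\xi')=\operatorname{ev}(\xi)$.

Enlarging the cover, choose $\xi_1,\dots,\xi_n$ with $\operatorname{ev}(\xi_{i+1})\notin\operatorname{ev}(\C\xi_1+\dots+\C\xi_i)$. This is possible because the latter set has dimension at most $i<n$. Then no nontrivial linear combination has $\operatorname{ev}=0$. Since $\PP^{n-1}$ is proper, the $\xi_i$ are independent at every point over $U$. So the reflexive pullback of $\Omega_C^1$ is free.

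Take the cover Galois, with group $G$. The free module is then $\cO_{\widetilde C}\otimes V$ for a representation $V$ of $G$. Inertia groups of divisors act trivially on $V$, and they generate $G$. So $\Omega_C^{[1]}$ is free. A klt variety with locally free tangent sheaf is smooth \cite[Theorem 6.1]{GKKP}.
\end{proof}

Since $M$ is klt, $\lambda$ and $\omega$ restrict to every prime divisor over $M$. The next estimate is in the spirit of \cite{Kal06}.

\begin{lemma}\label{rank}
Let $G$ be a prime divisor over $M$ whose centre has codimension $c$. Then $\omega|_G$ has rank at least $2(n-c)$.
\end{lemma}

\begin{proof}
Hamiltonian fields lift to the functorial resolution $\widetilde M$. So a tangent vector in $\ker\omega$ is killed by $dP$ for all $P\in\cP$. At a general point of $G$, the image of $TG$ in $T\widetilde M/\ker\omega$ thus has dimension at least $2n-c$. This quotient is symplectic of dimension at most $2n$, and the bound follows.
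\end{proof}

Let $M^+\subset M$ be the common zero set of $\cP_{<0}$. It consists of the points $z$ for which $\lim_{t\to0}t\cdot z$ exists, where $\Gm$ acts through the degree.

\begin{lemma}\label{shift}
Let $w$ be a multiple of $\ord_G$ centred on $M$, with $w|_R=\deg$. Then $w-\deg$ has a centre $V\subseteq M^+$ which dominates $C$, and $w(E)>0$. If $\lambda|_G\ne0$, then $V$ is not the zero section.
\end{lemma}

\begin{proof}
Take a transcendence basis $x_i$ of $\C(C)$, with $x_1$ homogeneous of positive degree and the others of degree zero. Write $\lambda=\sum\xi_i\,d\log x_i$. The forms $d\log x_i$ are independent in the logarithmic cotangent space along $G$. As $\lambda$ is regular, all $w(\xi_i)\ge0$. If all are positive, then $\lambda|_G=0$.

The $\xi_i$ have degree zero, and $w-\deg$ is trivial on $\C(C)$ and positive on $\cP_{<0}$. This proves the statements on $V$. On an equivariant resolution, $E$ is the contraction of $\lambda$ with the Euler field, so it vanishes at fixed points. It is constant on orbits, so it vanishes on $M^+$. Hence $w(E)>0$.
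\end{proof}

\begin{lemma}\label{nef}
Suppose that $E$ vanishes on $M_o$.
\begin{enumerate}
\item The ring $\cP_{\ge0}$ is finite over $R\cdot\cP_0$. In particular, $M^+\to C\times\Spec\cP_0$ is finite.
\item Let $V\subseteq M^+$ be a subvariety which dominates $C$ and is stable under $X_P$ for all $P\in\cP_0$. Let $D_V$ be a prime divisor on its normalization $V^\nu$, dominating a prime divisor $D\subset C$. If the image of $D_V$ contains the conormal bundle of $D$, then $D_V$ has multiplicity one in the pullback of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $P$ have the largest slope $\beta$ among the symbols of positive order not vanishing on $M_o$. Suppose $\beta>0$. The ideal of $M_o$ is the radical of the ideal generated by the symbols with $d>\beta k$. The derivation $X_P$ raises $d-\beta k$ by $\beta$, so it preserves this ideal and its radical. But $X_P(E)$ is a nonzero multiple of $P$, a contradiction.

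So $\cP_{>0}$ vanishes on $M_o$. Thus $\fm$ has no common zero on $\Proj\cP_{\ge0}=(M\setminus M_o)/\Gm$, which gives the finiteness.

(2) Let $z=(x,dx_1)$ be a general conormal vector of $D=\{x_1=0\}$. By (1), $P(z)\ne0$ for some $P\in\cP_0$ of positive order. Then $X_P(x_1)(z)\ne0$ by Euler's identity. The field $X_P$ lifts to $V^\nu$ by Seidenberg's theorem. If $x_1$ vanished doubly along $D_V$, then $X_P(x_1)$ would vanish on $D_V$.
\end{proof}

\subsection{The case of an endomorphism}

\begin{proposition}\label{Eend}
In type {\rm(End)}, $\dim M_o=n$.
\end{proposition}

\begin{proof}
Suppose $\dim M_o>n$.

\begin{claim}
The function $E$ vanishes on $M_o$, and $M^+$ has a component of dimension greater than $n$ which dominates $C$.
\end{claim}

\begin{proof}
Let $\alpha$ be $E$ or $\lambda$. Call a divisorial valuation centred in $M_o$ \emph{active} if $\alpha$ restricts nontrivially to its divisor. Extensions of active valuations are active, because the symbols of the source lie in $\cP'$ and $\alpha$ is preserved up to a scalar.

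Assume an active valuation exists. Take an equivariant log resolution of $\fb\cO_M$. For each active divisor $G$ on it, put $u_G=(\ord_G|_R)/|\ord_G|$. Let $\nu=\min u_G$.

If $w$ is active, then every divisor of the resolution lying over $o$ and containing the centre of $w$ is active. Hence, for $h\in R$,
\[w(h)\ge\sum_Gw(G)\ord_G(h)\ge\nu(h)\sum_Gw(G)\,|\ord_G|=\nu(h)\,|w|.\]
By (V3), each extension of $u_G$ is the restriction of an active $w$ with $|w|=1/q$. So $q\nu'\ge\nu$. By Lemma \ref{filtration} some $u_G$ is special, hence equal to $\deg$.

For $\alpha=E$ this contradicts Lemma \ref{shift}, so $E$ vanishes on $M_o$. For $\alpha=\lambda$, active valuations exist by Lemma \ref{rank}, and Lemma \ref{shift} gives the component.
\end{proof}

Let $V$ be such a component of largest dimension, and put $B=\Spec\cO(V)_0$. The fields $X_P$ with $P\in\cP_0$ preserve $\cP_{<0}$, hence $V$. Put $M'=\Spec\cP'$. It has a finite map to $M$, and the codifferential gives a birational morphism $\psi\colon M'\to M$.

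The map $\psi$ sends the preimage of $M^+$ into $M^+$, and it is a linear isomorphism on general fibres. So it permutes the dominating components of largest dimension. After iteration,
\[dF_y^*(V_{F(y)})=V_y\quad\text{for general }y.\]
Thus the dominating part $V'\subset M'$ of the preimage of $V$ is irreducible, and $\psi\colon V'\to V$ is birational.

Put $B'=\Spec\cO(V')_0$. Then $\dim B'=\dim B$, so the dominant map $B'\to B$ induced by $\psi$ is generically finite. The map $V'\to C\times B'$ is finite by Lemma \ref{nef}(1). Therefore, for every iterate of $F$,
\begin{equation}\label{finite}
\psi\colon V'\to V\text{ is finite and birational over a dense open subset of }B.
\end{equation}

\begin{claim}\label{horizontal}
A prime divisor of $V^\nu$ which dominates $B$ has image of codimension at most one in $C$.
\end{claim}

\begin{proof}
There are finitely many exceptions. By \eqref{finite}, they form a set closed under taking preimages. By (V2) and (V3), an exception restricts to a special valuation of $C$, so it lies over $o$. Since $V\cap M_o$ is finite over $B$, this forces $\dim V=\dim B+1$.

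Consider the projective birational morphism $\Proj\cP_{\ge0}\to\Spec\cP_0$. The fibre through the orbit of a general $z\in V$ lies in $M^+/\Gm$. So this orbit is an isolated point of the fibre, and by connectedness it is the whole fibre.

On the other hand, let $h\in\fm$ be homogeneous with $h(z)\ne0$. The divisor $\{h=0\}\subset M$ contains $\lim_{t\to0}t\cdot z$ and has no component in $M_o$. By properness it meets the fibre. This is a contradiction.
\end{proof}

At a general point $y$ of a prime divisor, $F$ has the form $x_1=y_1^e$ and $x_i=y_i$ for $i>1$. If $e>1$, then $dF_y^*$ has kernel $\C dx_1$, and its image does not contain $dy_1$.

\begin{claim}\label{irreducible}
The general fibre of $V^\nu\to C$ is irreducible.
\end{claim}

\begin{proof}
Call a prime divisor $D\subset C$ \emph{bad} if, for general $x\in D$, the scheme $V_x$ has a generically nonreduced component not containing $dx_1$. There are finitely many bad divisors.

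Each component of the preimage of a bad divisor is bad. This is clear if $e=1$. If $e>1$, then $dF_y^*$ maps the given component finitely onto a component of $V_y$ not containing $dy_1$. If $V_y$ were generically reduced there, $V$ would be smooth there. The birational map $V\times_{C,F}C\to V$ would then be a local isomorphism by Zariski's main theorem, contradicting the nonreducedness of $V_x$. Hence bad divisors are special, and there are none.

Together with Lemma \ref{nef}(2), this shows that every divisor of $V^\nu$ dominating a divisor of $C$ has multiplicity one over it. Let $\widetilde C$ be the normalization of $C$ in $\C(V)$. The map $V^\nu\to\widetilde C$ is surjective, as it has the zero section. So $\widetilde C\to C$ is quasi-\'etale, hence an isomorphism.
\end{proof}

\noindent{\bf End of the proof of Proposition \ref{Eend}.}
Let $\cV\subseteq\Omega_U^1$ be the nonzero saturated subsheaf spanned by the general fibres of $V$. Let $\gamma$ be a homogeneous form generating its determinant. Then $\deg\gamma>0$. Indeed, $\gamma$ extends to a resolution, so $\deg\gamma\ge0$. Equality would give a nonzero holomorphic form on the divisor defining $\deg$, which is birational to the rationally connected variety $X$.

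Thus $F^*\gamma=h\gamma$ with $h$ nonconstant, and $F^{j*}\gamma=h_j\gamma$ with $h_j=\prod_{i<j}F^{i*}h$. As there are no special divisors, the $h_j$ together have infinitely many prime factors.

Choose a dense open $C^\circ\subseteq U$ over which $V^\nu$ is flat with irreducible fibres spanning $\cV$. After iteration, some component $D=\{y_1=0\}$ of $\dv h$ meets $C^\circ$. The pullback of $D$ to $V^\nu$ contains the fibre over $o$, so it has a component dominating $B$. By Claim \ref{horizontal}, this is the unique component dominating $D$. By \eqref{finite}, its general point lies in the image of $\psi$. Hence $\cV_y\subseteq\operatorname{im}dF_y^*$ for general $y\in D$.

But $h(y)=0$ means that $e>1$ and that $\cV$ has a local section $dx_1+x_1\alpha$ near $F(y)$. Pulling it back and dividing by $y_1^{e-1}$ gives $dy_1\in\cV_y$. This is a contradiction.
\end{proof}

\subsection{The case of a toric cover}

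\begin{proposition}\label{Tend}
In type {\rm(Tor)}, $\dim M_o=n$.
\end{proposition}

\begin{proof}
Let $Z$ be a component of $M_o$, of codimension $c\le n$. Let $w$ be a Rees valuation of $\fb\cO_{M,Z}$. General elements $f_1,\dots,f_c\in R_l$ generate a reduction of this ideal. So the residues of $f_2/f_1,\dots,f_c/f_1$ are algebraically independent over $\C(Z)$.

Let $w'$ be any extension of $w$ to $\Frac\cP'$, with centre $Z'$ on $\Spec\cP'$. Let $\sigma'$ be the cone spanned by those $e_i$ for which $\mu_{e_i}$ vanishes on $Z'$. Let $L$ be its linear span and $Y'$ its affine toric variety. The birational morphism $Y'\to Y$ contracts no divisor.

Choose a basis $b_a$ of the cocharacter lattice whose last $\dim L$ members span $L$. Let $\chi_a$ be the dual characters, so that $\lambda=\sum\mu_{b_a}d\log\chi_a$.

\begin{claim}\label{toricclaim}
We have $\dim L=c$. The functions $\chi_a,\mu_{b_a}$ with $a\le n-c$ are algebraically independent on $Z'$. The restriction of $w'$ to $Y$ is a toric valuation lying in $\sigma'$.
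\end{claim}

\begin{proof}
By \eqref{toricsymbol}, the monomials of $Y'$ are regular at the generic point of $Z'$. This point maps into an orbit of $Y'$ lying over $o$. Locally and set-theoretically, the orbit is cut out by at most $\dim L$ equations. Hence $c\le\dim L$.

The $\mu_b$ with $b\in L$ vanish on $Z'$, and the $d\log\chi_a$ have logarithmic poles. So on the divisor defining $w'$,
\[\omega=\sum_{a\le n-\dim L}d\mu_{b_a}\wedge d\log\chi_a.\]
By Lemma \ref{rank}, this form has rank at least $2(n-c)$. The first two assertions follow.

The $n-1$ functions $\chi_1,\dots,\chi_{n-c},f_2/f_1,\dots,f_c/f_1$ therefore have algebraically independent residues. So the centre of $w'$ on the normalized blowup of $Y'$ along $\fb$ is a divisor lying over $o$. The integral closure of $\fb\cO_Y$ is the monomial ideal of elements of degree at least $l$. Thus the blowup and the divisor are toric.
\end{proof}

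By (V3), $w|_R$ is special, so we may scale $w$ to have $w|_R=\deg$. Then $\deg\in L$, and $E=\mu_{\deg}$ vanishes on $Z$. As $Z$ was arbitrary, Lemma \ref{nef} applies.

Suppose now that $c<n$. Let $V$ be the centre of $w-\deg$. By Lemma \ref{nef}(1), $\fb\cP$ and $\cP_l\cP$ have the same integral closure. For $P\in\cP_0$, the derivation $X_P$ preserves $\cP_l\cP$. It therefore lifts to the normalized blowup and is tangent to the exceptional divisors. So $w(X_Ph)\ge w(h)$ for all $h$, and $V$ is stable under $X_P$.

The centre of $w'-\deg$ on the generic fibre of $T^*Y_\reg$ is the linear subspace $L^\perp\otimes\C(Y)$. Indeed, the $\mu_b$ with $b\in L$ vanish on it. By Claim \ref{toricclaim}, the other $\mu_{b_a}$ are algebraically independent over the field generated by the $n-1$ functions above. The degree zero part of $\C(Y)$ is algebraic over that field.

This holds for every $w'$, with $L$ depending on $w'$. Let $\widetilde C\to C$ be the Galois closure of $F$, with group $G$. Over $\C(\widetilde C)$, the generic fibre of $V$ is thus the union of the conjugates of a linear subspace $\cV$. Each conjugate is spanned by invariant one-forms on the torus of $Y$.

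\begin{claim}
The subspace $\cV$ is $G$-invariant.
\end{claim}

\begin{proof}
It suffices to consider an element $s$ fixing pointwise a prime divisor $\widetilde D$, lying over $D\subset C$. At the generic point of $\widetilde D$, regard $\cV$ and $s\cV$ as subbundles of the pullback of $\Omega_U^1$. They have the same fibre there.

Suppose this fibre contains the conormal line of $D$. By Lemma \ref{nef}(2), the field of definition of $\cV$ is unramified at the divisor below $\widetilde D$. So $s\cV=\cV$.

Otherwise, the fibre injects into the fibre of the logarithmic cotangent bundle of $Y$, because the kernel of that map lies in the conormal line. This bundle is trivialized by the invariant forms. So $\cV$ and $s\cV$ are spanned by the same invariant forms.
\end{proof}

\noindent{\bf End of the proof of Proposition \ref{Tend}.}
The functions $h$ with $dh\in\cV$ form the algebraic closure of $\C(\chi_1,\dots,\chi_{n-c})$ in $\C(\widetilde C)$. This field is $G$-stable, so it contains a nonconstant $h\in\C(C)$. Since $h\in\C(Y)$, it lies in $\C(\chi_1,\dots,\chi_{n-c})$, and it has degree zero.

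Write $h=p/p'$ with coprime homogeneous $p,p'\in\fm$. At the generic point of the closed orbit of $Y'$, the function $h$ is a unit and $p$ vanishes. So $p$ and $p'$ vanish along a common divisor of $Y'$. As $Y'\to C$ contracts no divisor, they are not coprime. This contradiction shows that $c=n$.
\end{proof}

\section{The converse, and Proof of Corollary \ref{klt}}\label{S:last}

\begin{proposition}\label{converse}
A quotient of a projective toric variety $V$ by a finite group $G$ is of Fano type and admits a polarized endomorphism.
\end{proposition}

\begin{proof}
The first assertion is \cite[Corollary 5.2]{FG12}. Let $H$ be the quasi-torus acting on the Cox space $\mathbb A^s$ of $V$. The action of $G$ lifts to an extension of $G$ by $H$ acting on $\mathbb A^s$ \cite[Section 4.2.4]{ADHL}. This extension is reductive, and it contains a finite subgroup $G'$ mapping onto $G$. An invariant complement to $\fm^2$ in $\fm$ linearizes the action. The group $G'$ then permutes the $H$-weight spaces $V_\chi$.

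Take a large $q\equiv1\pmod{|G'|}$. Consider the homogeneous maps $V_\chi\to V_\chi$ of degree $q$ which commute with the stabilizer $G'_\chi$. By Serre's theorem on $\PP(V_\chi)/G'_\chi$, their values at any $x\ne0$ fill the joint eigenspace, containing $x$, of the stabilizer of the line $\C x$. There are finitely many such eigenspaces, and each has larger dimension than its projectivization. So a general such map vanishes only at $0$.

Transport these maps by $G'$ and take their product $F$. It commutes with $G'$, satisfies $F(hx)=h^qF(x)$ for $h\in H$, and preserves the semistable locus. So it descends to a polarized endomorphism of $V/G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{klt}]
We follow the plan used in \cite{JL26} for smooth varieties with Galois endomorphisms. By \cite[Theorem 1.3]{Yos21} and its proof, after iteration and an equivariant quasi-\'etale cover there is a Fano type fibration $\pi\colon X\to\mathcal A$ over an abelian variety. The endomorphism $f$ induces an int-amplified endomorphism $g$ of $\mathcal A$.

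After a dominant \'etale base change, the universal quasi-\'etale covers of the fibres form a flat polarized family with an action of a finite group $G$. The periodic points of $g$ are dense \cite[Theorem 5.1]{Fak03}. Over them, the members of the family are toric by Theorem \ref{main}.

There are finitely many polarized toric varieties of given dimension and degree \cite{LZ91}, and each has finitely many $G$-actions up to conjugacy. So a dense set of fibres of $\pi$ are isomorphic as polarized varieties. The scheme of polarized isomorphisms is of finite type. Hence $\pi$ is \'etale locally trivial over a dense open set.

The cokernel of $\pi_*T_X\to T_{\mathcal A}$ is therefore supported on a proper closed set $Z$. Suppose $\theta$ lifts a vector field defined near $a$. Then $h\mapsto\Tr(\theta f^*h)$, divided by the degree of $f$ on fibres, lifts the corresponding vector field near $g(a)$. So $g^{-1}(Z)\subseteq Z$, and $Z=\emptyset$ by \cite[Lemma 4.1]{Men20}. The flows of lifted vector fields make $\pi$ a fibre bundle.

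As $\pi_2(\mathcal A)=0$, the group $\pi_1(X_\reg)$ is an extension of $\pi_1(\mathcal A)$ by $G$. It has a subgroup of finite index meeting $G$ trivially. The corresponding quasi-\'etale cover is a bundle over an \'etale cover of $\mathcal A$, with toric fibre.
\end{proof}

\end{document}
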